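\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\tr}{\mathbf{tr}}
\newcommand{\vol}{\mathbf{vol}}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\dv}{\mathbf{div}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Monotonicity under non-negative curvature]{Huisken's monotonicity formula and unique continuation under non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hamilton's extension of Huisken's monotonicity formula requires non-negative sectional curvature and parallel Ricci curvature. We show that, on non-collapsed manifolds, the second assumption can be removed at the cost of an arbitrarily small power of the ratio of scales. We also show that some loss is unavoidable: in almost Euclidean manifolds with non-negative curvature operator, the density at infinity of an embedded minimal plane gives no bound on its area ratios. The same construction yields a non-negatively curved Alexandrov space, smooth away from one point, with a non-zero harmonic function vanishing to infinite order. Hence strong unique continuation fails on Alexandrov spaces and on non-collapsed Ricci limit spaces.
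\end{abstract}

\maketitle

\section{Introduction}

Monotonicity formulas carry information from large scales to small ones. Huisken's formula \cite{Hu} does this for the area of a mean curvature flow, and the frequency function \cite{GaLi,Po} does it for the growth of a solution of a linear equation. On a Riemannian manifold, both can be derived from Hamilton's matrix version \cite{Ha1} of the Li-Yau estimate \cite{LiYa},
\begin{equation}\label{matrix}
\nabla^2\log\rho_t\geq-\frac{1}{2t}I.
\end{equation}
It holds for positive solutions of the heat equation on a compact manifold with non-negative sectional curvature and parallel Ricci curvature.

Let $p_T$ be the heat kernel of an $n$-dimensional manifold $N$. For an $m$-dimensional submanifold $M$ with volume measure $\mu$, set
\[
\Ent_T(M)=\sup_{x\in N}\,(4\pi T)^{\frac{n-m}{2}}\int_Mp_T(x,y)\,d\mu(y).
\]
Under the above assumptions, the formula of Huisken and Hamilton \cite{Hu,Ha2} shows that a mean curvature flow $M_t$ satisfies
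\begin{equation}\label{HH}
\Ent_T(M_t)\leq\Ent_{T+t}(M_0).
\end{equation}
Lee \cite{Le} found sharp versions of (\ref{matrix}) and of the monotonicity formula for equations with a drift, under the same two curvature assumptions.

A manifold with parallel Ricci curvature is locally a product of Einstein manifolds, so this assumption is very restrictive. It is absent from the Li-Yau estimate, from the K\"ahler analogue of (\ref{matrix}) \cite{CaNi}, and from the lower area bounds which follow from Brendle's Sobolev inequality \cite{Br}. Without it, the versions of (\ref{matrix}) in \cite{Ha1,LiZh} contain errors depending on derivatives of the curvature. One does not expect (\ref{matrix}) itself to survive, since harmonic functions on a flat cone can have unbounded Hessian. The more important question is whether its consequences, upper density bounds and unique continuation, follow from non-negative curvature alone. Our first result says that (\ref{HH}) almost does.

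\begin{thm}\label{almost}(Almost monotonicity)
Let $N$ be a complete $n$-dimensional manifold with non-negative sectional curvature, and let $\varphi:M\times[0,t]\to N$ be a proper smooth mean curvature flow of any dimension. Assume that $\vol\,B(x,R)\geq vR^n$ for all $x$, where $R^2=T+t$ and $v>0$. Then, for every $\eps>0$,
\[
\Ent_T(M_t)\leq C(n,v,\eps)\left(1+\frac tT\right)^{\eps}\Ent_{T+t}(M_0).
\]
\end{thm}

The constant involves no upper curvature bound and no injectivity radius. It is natural to expect that a better choice of kernel would give $\eps=0$. This is false, even for static flows.

\begin{thm}\label{density}(Failure of density bounds)
For every $\eps>0$ there is $\Theta<\infty$ with the following property. For every $K$, there are a complete smooth metric on $\Real^6$ and a properly embedded minimal surface $\Sigma$ diffeomorphic to $\Real^2$ such that
\begin{enumerate}
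\item the curvature operator is non-negative,
\item every ball has at least $1-\eps$ times the Euclidean volume,
\item $\limsup_{T\to\infty}\Ent_T(\Sigma)\leq\Theta$ and $\sup_T\Ent_T(\Sigma)\geq K$.
\end{enumerate}
\end{thm}

Here $\Ent_T$ is comparable to the largest area ratio at scale $\sqrt T$ (see (\ref{compare})). Therefore no quantity uniformly comparable to the area ratios can be monotone, or monotone up to a constant factor, on these manifolds. Products with Euclidean spaces give examples whenever $m\geq2$ and $n-m\geq4$.

For the frequency, even the qualitative conclusion is lost.

\begin{thm}\label{sucp}(Failure of strong unique continuation)
For every $\eps>0$ there is a continuous Riemannian metric $G$ on $\Real^{22}$, which is $(1+\eps)$-bi-Lipschitz to the Euclidean metric, such that
\begin{enumerate}
\item away from the origin, $G$ is smooth and has positive curvature operator,
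\item $(\Real^{22},G)$ is a non-collapsed limit of complete smooth manifolds with non-negative curvature operator,
\item there is a harmonic function $U\not\equiv0$ of polynomial growth on $(\Real^{22},G)$ such that $U(x)=O(|x|^j)$ as $x\to0$, for every $j$.
\end{enumerate}
\end{thm}

By (2), this is an Alexandrov space of non-negative curvature. All of its tangent cones are Euclidean. Deng and Zhao \cite{DeZh} showed that strong unique continuation can fail on $RCD(K,N)$ spaces, using a collapsed example with a horn singularity. To our knowledge, the problem was open for Alexandrov spaces. For smooth manifolds, Theorem \ref{sucp} has the following consequence.

\begin{cor}\label{doubling}(Failure of doubling estimates)
For every $\eps>0$ there is $\Theta<\infty$ with the following property. For every $K$, there are a complete smooth $22$-dimensional manifold satisfying (1) and (2) of Theorem \ref{density}, a harmonic function $U\not\equiv0$ on a ball $B_1=B(x,1)$, and $r<\frac14$ such that
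\[
\sup_{B_1}|U|\leq\Theta\sup_{B_{1/2}}|U|\quad\text{ and }\quad\sup_{B_{2r}}|U|\geq K\sup_{B_r}|U|.
\]
\end{cor}

We have not tried to minimize the dimensions. We do not settle whether density bounds fail for hypersurfaces, nor whether a non-zero harmonic function on an Alexandrov space can vanish on an open set.

Both examples are cones with slowly varying cross sections. Such metrics were used under a Ricci lower bound in \cite{Pe2,CoNa}, and a space with non-unique tangent cones at infinity was recently used against Yau's dimension bound for harmonic functions \cite{Op}. The idea of moving a solution from one mode to the next goes back to \cite{Pl,Mi}. Non-negative sectional curvature forces the cross sections to be monotone, so they converge and cannot run through loops. The new point is that a monotone and convergent family of metrics can still carry a closed geodesic to arbitrarily large length, or an eigenfunction to arbitrarily large eigenvalue. At each moment we enlarge the metric essentially only on a small set, and we keep moving this set.

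In section 2, we show how such families give exact minimal surfaces and harmonic functions. Theorem \ref{almost} is proved in section 3, which does not depend on section 2. Theorem \ref{density} is proved in section 4, and Theorem \ref{sucp} and Corollary \ref{doubling} in section 5.

\section{Preliminaries}

This section contains the general results behind the two examples. Let $Y=S^{n-1}$ with $n\geq3$, and let $\bar g$ be the unit round metric. We normalize the curvature operator so that $\Rm(\bar g)=I$. A smooth family of metrics $g_\tau$ on $Y$ is \emph{admissible} if
\[
\partial_\tau g_\tau>0\quad\text{ and }\quad\Rm(g_\tau)>I.
\]

A \emph{speed} is a smooth function $\sigma(\tau)\in(0,1]$ whose first ten derivatives are bounded in absolute value by $\sigma^{1/2}$. There is a speed below any positive continuous function: take $\sigma=\zeta^{20}$, where $\zeta>0$ is a locally finite sum of sufficiently small bump functions. A statement holds \emph{for slow speeds} if it holds for all speeds below some positive continuous function.

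Given $\sigma$, let $s=-\log r$ and define $\tau(s)$ by $\frac{d\tau}{ds}=\sigma(\tau)$, $\tau(0)=0$. We write $O(\sigma^a)$ for a quantity whose derivatives in $(y,s)\in Y\times\Real$ of order at most four are bounded by $C(\tau)\sigma^a$, where $C$ is locally bounded and independent of $\sigma$. For instance, $\partial_s\sigma=\sigma\sigma'=O(\sigma^{3/2})$. We consider metrics of the form
\begin{equation}\label{cone}
G=dr^2+r^2(g_\tau+e),\qquad e=\sigma e_1(y,\tau)+O(\sigma^{4/3}),
\end{equation}
where $e$ is a smooth family of symmetric tensors on $Y$ and $e_1$ is independent of $\sigma$.

\begin{thm}\label{curv}
If $g_\tau$ is admissible, then (\ref{cone}) has positive curvature operator for slow speeds.
\end{thm}

The correction $e$ leaves enough room to turn approximate solutions into exact ones.

\begin{thm}\label{geod}
Let $\gamma_\tau$ be a smooth family of embedded closed geodesics of $g_\tau$. For slow speeds, there is a metric (\ref{cone}) in which the surface $\Sigma=\{(r,y):y\in\gamma_{\tau(s)}\}$ is minimal. Moreover, $e=0$ on any open interval where $\gamma_\tau$ is constant and $g_\tau$ changes only by scaling.
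\end{thm}

\begin{thm}\label{eigen}
Let $g_\tau$, $\tau\in\Real$, be invariant under an involution of $Y$. Let $u_\tau$ be a smooth family of odd functions with $\Delta_{g_\tau}u_\tau=-\lambda(\tau)u_\tau$, and define $\alpha(\tau)>0$ by $\alpha(\alpha+n-2)=\lambda$. Assume that each set $\Omega_\tau=\{du_\tau\neq0\}$ is connected and has full measure. For slow speeds, there is a metric (\ref{cone}) on $\{r>0\}$ with a harmonic function
\[
U=\exp\left(-\int_0^s\alpha\,ds\right)\left(u_\tau+O(\sigma)\right).
\]
\end{thm}

No spectral gap is assumed in Theorem \ref{eigen}, so $\lambda(\tau)$ is free to cross other eigenvalues. We now prove the three statements.

\begin{proof}[Proof of Theorem \ref{curv}]
Let $k=g_\tau+e$ and $P=\frac12k^{-1}\partial_sk$. The level sets of $r$ have shape operator $r^{-1}(I-P)$. Split the two-vectors as $\Lambda^2TY\oplus(\partial_r\wedge TY)$. By the Gauss and Riccati equations, the diagonal blocks of $r^2\Rm(G)$ are
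\[
\Rm(k)-\Lambda^2(I-P)\quad\text{ and }\quad P-P^2-\partial_sP.
\]
The first is within $C(\tau)\sigma$ of $\Rm(g_\tau)-I>0$. The second is within $C(\tau)\sigma^{4/3}$ of $\frac\sigma2g_\tau^{-1}\partial_\tau g_\tau>0$. By the Codazzi equation, the off-diagonal block is bounded by a multiple of $|\nabla P|\leq C(\tau)\sigma$. Its square is of order $\sigma^2$, while the product of the least eigenvalues of the diagonal blocks is of order $\sigma$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geod}]
It suffices to consider variations $V$ of $\Sigma$ which are tangent to $Y$ and normal to $\gamma_\tau$. In the metric $dr^2+r^2g_\tau$, the first variation of area is $\int_\Sigma g_\tau(Z,V)$ for a normal field $Z$ along $\gamma_\tau$. By scale invariance, $Z$ is a smooth function of the point of $\gamma_\tau$ and of $\tau$, $\partial_s\tau$, $\partial_s^2\tau$. It vanishes when $\partial_s\tau=\partial_s^2\tau=0$, since the cone over a geodesic is minimal.

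If $\phi$ vanishes on $\Sigma$, then the first variation in $dr^2+r^2\exp(2\phi)g_\tau$ is
\[
\int_\Sigma g_\tau(Z,V)+(2-|\nabla^\Sigma r|^2)\,d\phi(V).
\]
It vanishes if the normal gradient of $\phi$ along $\gamma_\tau$ is $-Z/(2-|\nabla^\Sigma r|^2)$. Extend this gradient to a function which is linear in the normal coordinates of a tubular neighborhood of $\gamma_\tau$, and multiply by a cut off function independent of $\sigma$. Then $\phi=\sigma\phi_1(y,\tau)+O(\sigma^{3/2})$, as required. Finally, the cone over a geodesic is minimal in any warped product, so $Z=0$ on the intervals in the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
We choose $k=g_\tau+e$ with the same volume form as $g_\tau$. Let $J=\partial_\tau\log d\vol_{g_\tau}$. The function $\exp(-\int\alpha\,ds)\psi$ is harmonic if and only if
\begin{equation}\label{harm}
\mathcal L\psi+\dv_{g_\tau}\left((k^{-1}-g_\tau^{-1})d\psi\right)=0,
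\end{equation}
where $d$ is the differential on $Y$ and
\[
\mathcal L=\partial_s^2-(2\alpha+n-2-\sigma J)\partial_s+\Delta_{g_\tau}+\lambda-\sigma(\alpha'+\alpha J).
\]
We have $\mathcal Lu_\tau=\sigma F_1(y,\tau)+O(\sigma^{3/2})$. We first move this error into the open set $\Omega=\{(y,\tau):y\in\Omega_\tau\}$, and then absorb it into $k$.

We claim that there are smooth functions $h>0$ and $W\geq0$ of $(y,\tau)$, with $W$ even and supported in $\Omega$, such that
\begin{equation}\label{barrier}
(\Delta_{g_\tau}+\lambda-W)h\leq-h.
\end{equation}
Fix $\tau$. Let $0\leq\chi\leq1$ be smooth and equal to $1$ near the compact null set $Y\setminus\Omega_\tau$, and let $\bar\chi$ be its mean. Solve $\Delta_{g_\tau}h=-2(\lambda+1)(\chi-\bar\chi)$ with $h$ of mean $1$. By the $W^{2,p}$ estimate, $h\to1$ uniformly as the measure of the support of $\chi$ tends to $0$. So we can arrange that $h>0$ and $(\Delta_{g_\tau}+\lambda+1)h<0$ on $Y\setminus\Omega_\tau$. This persists for nearby $\tau$, and a partition of unity in $\tau$ gives $h$ for all $\tau$. The closed set $\{(\Delta_{g_\tau}+\lambda+1)h\geq0\}$ lies in $\Omega$, and we take $W$ sufficiently large on it. This proves the claim.

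By (\ref{barrier}) and the maximum principle, $\Delta_{g_\tau}+\lambda-W$ is invertible on $Y$. Let $v_1=-(\Delta_{g_\tau}+\lambda-W)^{-1}F_1$. Then
\[
F_2:=\mathcal Lu_\tau+(\mathcal L-W)(\sigma v_1)=O(\sigma^{3/2}).
\]
Since $|\partial_s\log\sigma|\leq\sigma^{1/2}$, for slow speeds we have
\[
(\mathcal L-W)(\sigma^{4/3}h)\leq\sigma^{4/3}\left(-h+C(\tau)\sigma^{1/2}\right)<-|F_2|.
\]
Hence the problem $(\mathcal L-W)v_2=-F_2$ on $Y\times[-S,S]$ with zero boundary values has a unique solution. It is odd and $|v_2|\leq\sigma^{4/3}h$. Letting $S\to\infty$ along a subsequence, we obtain a solution on $Y\times\Real$. Schauder estimates on unit intervals of $s$ give $v_2=O(\sigma^{4/3})$ and $dv_2=O(\sigma^{4/3})$. With $v=\sigma v_1+v_2$ and $\psi=u_\tau+v$, we have $\mathcal L\psi=Wv$.

The function $Wv$ is odd, so it has mean zero on each copy of $Y$. For $\tau$ near a given value, the support of $W$ lies in a fixed connected open set whose closure is in $\Omega_\tau$. We apply the Poincar\'e lemma with compact supports in this set, which is given by a linear operator preserving $C^j$ bounds, and then use a partition of unity in $\tau$. This gives vector fields
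\[
Z=\sigma Z_1(y,\tau)+O(\sigma^{4/3}),\qquad\dv_{g_\tau}Z=-Wv,
\]
supported in a closed subset of $\Omega$ independent of $\sigma$.

On this subset and for slow speeds, $\xi=\nabla^{g_\tau}\psi$ is non-zero and $|Z|/|\xi|$ is as small as we like. Let
\[
A=I+\frac{Z\otimes\xi+\xi\otimes Z}{|\xi|^2}-\frac{\left<Z,\xi\right>\xi\otimes\xi}{|\xi|^4}+b\left(I-\frac{\xi\otimes\xi}{|\xi|^2}\right).
\]
By the implicit function theorem, there is a smooth $b=b(\xi,Z)$ with $b(\xi,0)=0$ and $\det A=1$. Extend $A$ by the identity and set $k^{-1}=Ag_\tau^{-1}$. Since $A\xi=\xi+Z$, equation (\ref{harm}) holds, and $e=k-g_\tau$ has the form required in (\ref{cone}).
\end{proof}

\section{A monotonicity formula without parallel Ricci curvature}

In this section, we prove Theorem \ref{almost}. Huisken's computation needs a function close to $d^2/2$ with Hessian almost at least $I$, whereas the curvature assumption bounds the Hessian of $d^2/2$ from above. The next lemma supplies such a function at conical scales. It is a version of a theorem of Nepechiy \cite{Ne}, which builds on \cite{Pe1,Ka}. We prove the form that we need, using basic facts on Alexandrov spaces from \cite{BGP}. A function is \emph{$a$-convex} if its second derivative along every unit speed geodesic is at least $a$ in the sense of distributions.

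\begin{lem}\label{convex}
Let $(N_i,x_i)$ be complete $n$-dimensional manifolds with non-negative sectional curvature which converge to an $n$-dimensional metric cone $X$ based at its vertex. Let $0<\delta<1$. For all large $i$, there is a $(1-\delta)$-convex function $F_i$ on $B(x_i,1/\delta)$ with $|F_i-\frac12d^2(x_i,\cdot)|\leq\delta$.
\end{lem}

\begin{proof}
Write $X=\Real^k\times X''$ with $X''$ a cone, and write points as $x=(x',x'')$. We use downward induction on $k$. Functions and points on $X$ are transferred to $N_i$ by Gromov-Hausdorff approximations.

Let $|x|$ be the distance to the vertex and $\left<a,x\right>=\frac12(|a|^2+|x|^2-d^2(a,x))$. Let $s_i\to\infty$ sufficiently slowly, let $q_i^a\in N_i$ correspond to $s_ia$, and set
\[
\beta_i^a=\frac{s_i^2|a|^2-d^2(q_i^a,\cdot)}{2s_i}.
\]
Then $\beta_i^a\to\left<a,\cdot\right>$ locally uniformly, and $\beta_i^a$ is $(-1/s_i)$-convex.

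Let $\eta=\delta^2/4$ and $\Psi(x)=\frac12|x|^2+\eta|x''|$. We claim that, for each $y\in X$, there are $0<\kappa<\rho<1$ and, for large $i$, $(1-\delta)$-convex functions $f_i\leq\Psi+\delta/2$ on $B(y,2\rho)$ such that
\begin{equation}\label{patch}
f_i\geq\Psi+\kappa\ \text{ on }B(y,\kappa),\qquad f_i\leq\Psi\ \text{ outside }B(y,\rho).
\end{equation}
Granting this, cover the closed ball of radius $1+1/\delta$ by finitely many of the balls $B(y,\kappa/2)$. At each point, let $F_i$ be the maximum of those corresponding $f_i$ which are defined there. By (\ref{patch}), no $f_i$ attains the maximum near the boundary of its domain. So $F_i$ is $(1-\delta)$-convex and $\Psi\leq F_i\leq\Psi+\delta/2$, which proves the lemma.

To prove the claim, let $\delta'=\delta/100$. Suppose first that $y''\neq0$, a case which does not occur if $k=n$. The tangent cone at $y$ splits off $\Real^{k+1}$. By induction and a diagonal argument, for small $\rho$ and large $i$ there are $(1-\delta')$-convex functions $Q_i$ on $B(y,2\rho)$ within $\delta'\rho^2$ of $\frac12d^2(y,\cdot)$. Let $\hat y=(0,y''/|y''|)$ and
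\begin{equation}\label{fi}
f_i=\beta_i^y-\tfrac12|y|^2+\eta\beta_i^{\hat y}+(1-\tfrac\delta3)Q_i+3\delta'\rho^2.
\end{equation}
We have $\left<\hat y,x\right>\leq|x''|$ with equality at $y$. Therefore
\begin{equation}\label{upper}
f_i\leq\Psi-\tfrac\delta6d^2(y,\cdot)+4\delta'\rho^2+o(1),
\end{equation}
and $f_i\geq\Psi+\delta'\rho^2$ near $y$. The claim follows in this case.

Suppose next that $y''=0$. For small $\omega$, choose $\omega$-separated points $c_1,\dots,c_L$ in the unit ball of $\{0\}\times X''$ with $L\geq c(X)\omega^{k-n}$. (If $k=n$, we choose none.) A slab of width $2\omega$ in the unit ball of $\Real^{n-k}$ contains at most $C(n)\omega^{k-n+1}$ points which are $\omega$-separated. Fix $\omega$ so that this number is less than $L$. Let $e_1,\dots,e_k$ be the standard basis of $\Real^k$, put $b_i^a=\beta_i^a-\left<a,y\right>$, and define
\[
Q_i=\sum_{a=\pm e_j}\left(b_i^a+\frac{(b_i^a)^2}{4}\right)+\sum_{a=c_l}\left(\frac{\eta b_i^a}{2L}+\frac{(b_i^a)^2}{2\omega^2}\right).
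\]
For small $\rho$, each summand is an increasing function of $b_i^a$ on $B(y,2\rho)$. So the second derivative of $Q_i$ along a geodesic with unit tangent $\nu$ is at least
\begin{equation}\label{frame}
\frac12\sum_{a=\pm e_j}\left<w^a,\nu\right>^2+\frac1{\omega^2}\sum_{a=c_l}\left<w^a,\nu\right>^2-o(1),
\end{equation}
where $s_iw^a$ is the initial velocity of a minimizing geodesic reaching $q_i^a$ at time $1$.

Consider any limit of these vectors in orthonormal frames as $i\to\infty$. By Toponogov's theorem, it satisfies $|w^a|=|a|$ and $|w^a-w^{\tilde a}|\geq d(a,\tilde a)$. It follows that $w^{-e_j}=-w^{e_j}$, that the $w^{e_j}$ are orthonormal, and that the $w^{c_l}$ are $\omega$-separated points in the unit ball of their orthogonal complement. By the choice of $\omega$, these points lie in no slab of width $2\omega$. Hence (\ref{frame}) is at least $1-o(1)$.

The limit of $Q_i$ vanishes at $y$. For small $\rho$, it is at most $\frac12|x'-y'|^2+\eta|x''|$. Define $f_i$ by (\ref{fi}) without the term $\eta\beta_i^{\hat y}$. Then (\ref{upper}) and the lower bound near $y$ hold again, which proves the claim.
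\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
Let $\mu_t$ be the volume measure of $M_t$ and $D_t(r)=\sup_xr^{-m}\mu_t(B(x,r))$. The two-sided Gaussian bounds of \cite{LiYa} and the Bishop-Gromov inequality give
\begin{equation}\label{compare}
C(n,v)^{-1}D_t(r)\leq\Ent_{r^2}(M_t)\leq C(n,v)D_t(r),\qquad r\leq R.
\end{equation}

Fix $x$ and let $d=d(x,\cdot)$. We denote intermediate times by $s$. By Hessian comparison and the smoothing theorem of \cite{GrWu}, there is a smooth function $q$ on $B(x,2)$ with $|q-d^2|\leq\frac1{16}$ and $\nabla^2q\leq3I$. As in \cite{Ec}, the function
\[
\phi=\left(\tfrac12-q-3n(s-s_1)\right)_+^3,\qquad s_1\leq s\leq s_1+\tfrac1{16n},
\]
is a subsolution of the heat equation on $M_s$. It is supported in $B(x,1)$ and is at least $(3/16)^3$ on $B(x,\frac14)$. Since $\int\phi\,d\mu_s$ is non-increasing, scaling, covering and iteration give
\begin{equation}\label{short}
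D_s(r)\leq C(n)D_0(r)\quad\text{ for }s\leq r^2.
\end{equation}
This proves the theorem if $t\leq T$, so assume that $t>T$.

For $r^2\leq t$, let $A(r)=\sup_{t-r^2\leq s\leq t}r^{-m}\mu_s(B(x,r))$. Fix $\theta>0$ with $\theta^2\leq\frac1{16n}$. Call $r$ \emph{good} if, after scaling $r$ to $1$, there is a smooth function $F$ on $B(x,2)$ with $\nabla^2F\geq(1-\delta)I$ and $|F-d^2/2|\leq\delta$, where $\delta=\theta^8$. We claim that
\begin{equation}\label{step}
A(\theta r)\leq C_0(n)A(r)\quad\text{ if $r$ is good.}
\end{equation}

Let $r=1$. Convexity along the geodesic of length $2\sqrt\delta$ in the direction of $\nabla F$ gives $|\nabla F|\leq d+2\sqrt\delta$ on $B(x,1)$. Fix $s_0\in[t-\theta^2,t]$, and let $s_1=t-\frac1{16n}$, $a=s_0+\theta^2-s$, and $\rho=a^{-m/2}\exp(-F/2a)$. If $\vec H$ is the mean curvature vector, then for $s_1\leq s\leq s_0$
\[
\begin{split}
\frac d{ds}\int\phi\rho\,d\mu_s&\leq\int\phi\left(\partial_s\rho+\tr_{M_s}\nabla^2\rho+2\langle\vec H,\nabla\rho\rangle-|\vec H|^2\rho\right)d\mu_s\\
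&\leq\int\phi\rho\left(\frac{m-\tr_{M_s}\nabla^2F}{2a}+\frac{|\nabla F|^2-2F}{4a^2}\right)d\mu_s\\
&\leq C(n)\sqrt\delta\,\theta^{-4}\int\phi\rho\,d\mu_s=C(n)\int\phi\rho\,d\mu_s.
\end{split}
\]
At time $s_1$ we have $\rho\leq C(n)$. At time $s_0$ we have $\phi\rho\geq c\,\theta^{-m}$ on $B(x,\theta)$ with an absolute constant $c>0$. This proves (\ref{step}).

Now fix $\theta$ so small that $C_0\leq\theta^{-\eps}$. The function $\mathcal V(r)=r^{-n}\vol\,B(x,r)$ is non-increasing, and lies between $v$ and the Euclidean value for $r\leq R$. There is $\eta=\eta(n,v,\theta)>0$ such that $r$ is good whenever $r\leq\eta R$ and $\mathcal V(\eta r)-\mathcal V(r/\eta)\leq\eta$. Indeed, a rescaled sequence of counterexamples with $\eta\to0$ would subconverge to an $n$-dimensional metric cone by \cite{ChCo}. This contradicts Lemma \ref{convex} after smoothing.

Hence all but $C(n,v,\eps)$ of the scales $\theta^j\sqrt t$ are good. At the remaining ones we use $A(\theta r)\leq\theta^{-m}A(r)$. Therefore $A(\sqrt T)\leq C(t/T)^{\eps}A(\sqrt t)$. By (\ref{short}), $A(\sqrt t)\leq CD_0(\sqrt t)\leq CD_0(R)$. The result follows from (\ref{compare}).
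\end{proof}

\section{On the failure of density bounds}

In this section, we prove Theorem \ref{density}. The holomorphic curve $\zeta\mapsto(\zeta^p,\zeta^{p+1})$ has density $p$ at the origin and $p+1$ at infinity. We use curvature to reverse this transition, at a cost in volume which is summable in $p$.

On $S^5\subset\Cx^3$, let
\[
\ell_p=\tfrac12\log\left(p^2|z_1|^2+(p+1)^2|z_2|^2+(p+2)^2|z_3|^2\right).
\]
This is the logarithm of the length of the Killing field generating the circle action with weights $(p,p+1,p+2)$. In every $C^j$ norm, $\ell_p=\log p+O(1/p)$. For $0\leq\vartheta\leq\pi/2$, consider the orbit
\[
\gamma_{p,\vartheta}(\theta)=\tfrac1{\sqrt2}\left(\cos\vartheta\,e^{ip\theta},\,e^{i(p+1)\theta},\,\sin\vartheta\,e^{i(p+2)\theta}\right).
\]
It is embedded because consecutive integers are coprime. If $w$ is invariant under the action, then an orbit is a geodesic of $e^{2w}\bar g$ exactly when $d(w+\ell_p)=0$ along it. In particular, $\gamma_{p,0}$ is a geodesic for $w_p=\ell_p(\gamma_{p,0})-\ell_p$.

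\begin{lem}\label{family}
For small $\eps>0$, there is $p_0$ such that the following holds for all $p_1>p_0$. There are an admissible family $g_\tau=e^{2w-2\kappa(\tau)}\bar g$, $0\leq\tau\leq1$, and a smooth family of embedded closed $g_\tau$-geodesics $\gamma_\tau$ from $\gamma_{p_0,0}$ to $\gamma_{p_1,0}$, up to a permutation of the coordinates. Here $w=w(y,\tau)$ satisfies $|w|\leq\eps$, and $\eps\leq\kappa\leq2\eps$. Near both ends $w$ and $\gamma_\tau$ are independent of $\tau$, and $w=w_{p_1}$ near $\tau=1$.
\end{lem}

\begin{proof}
Let $a_p=p^{-3/2}$ and
\[
w_{p,\vartheta}=a_p\tanh\left(\frac{\ell_p(\gamma_{p,\vartheta})-\ell_p}{a_p}\right).
\]
Then $\gamma_{p,\vartheta}$ is a geodesic of $e^{2w_{p,\vartheta}}\bar g$. Since $\ell_p(\gamma_{p,\vartheta})$ increases with $\vartheta$, so does $w_{p,\vartheta}$ at every point. Moreover,
\[
|w_{p,\vartheta}|\leq a_p,\qquad\|w_{p,\vartheta}\|_{C^2}\leq C\left(a_p+\frac1p+\frac1{a_pp^2}\right)\leq Cp^{-1/2}.
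\]

After a cyclic permutation of the coordinates, $\gamma_{p,\pi/2}$ becomes $\gamma_{p+1,0}$. The condition that a fixed curve be a geodesic of $e^{2w}\bar g$ is affine in $w$. So we can keep the curve fixed and interpolate linearly from $w_{p,\pi/2}$ to $w_{p+1,0}$. We alternate these two moves for $p_0\leq p<p_1$, and finally interpolate to $w_{p_1}$. Each move is parametrized so that it is constant near its ends.

The function $w$ can decrease only during the interpolations. Hence
\[
\int_0^1\sup_Y(\partial_\tau w)_-\,d\tau\leq2\sum_{p\geq p_0}a_p+\frac C{p_1}\leq Cp_0^{-1/2}.
\]
For large $p_0$, there is therefore a function $\kappa$ decreasing from $2\eps$ to $\eps$ with $\partial_\tau(w-\kappa)>0$. Also $\Rm(g_\tau)\geq e^{2\eps}(1-Cp_0^{-1/2})I>I$.
\end{proof}

The next lemma closes up the manifold and the surface. Fix a smooth function $f$ on $[0,4]$ with $f=r$ on $[0,1]$, $f''<0$ on $(1,4]$, and $f'(4)>e^{-\eps}$.

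\begin{lem}\label{cap}
For large $p$, the ball $\{r\leq4\}\subset\Cx^3$ has a smooth metric with non-negative curvature operator and contains an embedded minimal disc with the following properties. On $\{r\geq3\}$, the metric is $dr^2+f^2e^{2w_p}\bar g$ and the disc is the cone over $\gamma_{p,0}$. On $\{r\leq1\}$, the metric is Euclidean and the disc has area at least $p\pi$.
\end{lem}

\begin{proof}
Consider metrics $dr^2+f^2e^{2W}\bar g$, where $W$ depends only on $r$ and the $|z_j|^2$, and surfaces
\[
\left(r;\ \cos\alpha(r)\,e^{ip\theta},\ \sin\alpha(r)\,e^{i(p+1)\theta},\ 0\right).
\]
Both are invariant under the circle action, complex conjugation, and $z_3\mapsto-z_3$. So the surface is minimal if and only if $\alpha$ is critical for $\int fe^{W+\ell_p}q\,dr$, where $q=(1+f^2e^{2W}\alpha'^2)^{1/2}$. The Euler-Lagrange equation is
\begin{equation}\label{ode}
\frac d{dr}\left(\frac{f^3e^{3W+\ell_p}\alpha'}{q}\right)=fe^{W+\ell_p}\left(q\,\partial_\alpha\ell_p+\left(2q-\frac1q\right)\partial_\alpha W\right).
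\end{equation}

On $\{r\leq1\}$, take $W=0$ and the holomorphic curve $\frac1{\sqrt2}(\zeta^p,\zeta^{p+1},0)$, whose area there is $(p+\frac12)\pi$. At $r=1$ it has $\alpha=\pi/4$ and $\alpha'=O(1/p)$. Since $\partial_\alpha\ell_p=O(1/p)$, it continues to a solution $\alpha_0$ of (\ref{ode}) with $W=0$ on $[1,4]$, and $\alpha_0=\pi/4+O(1/p)$ in every $C^j$ norm.

Let $\chi(r)$ be a cut off function equal to $1$ for $r\leq2$ and to $0$ for $r\geq3$. Set
\[
\alpha=\tfrac\pi4+\chi\left(\alpha_0-\tfrac\pi4\right),\qquad W=(1-\chi)w_p+b(r)\left(|z_2|^2-\sin^2\alpha(r)\right).
\]
The values of $W$ on the surface do not depend on $b$, while $b$ contributes $b\sin2\alpha$ to $\partial_\alpha W$. Hence (\ref{ode}) determines $b$. It vanishes outside $[2,3]$ and is $O(1/p)$ in every $C^j$ norm.

The metric $dr^2+f^2\bar g$ has non-negative curvature operator, which is positive for $r>1$. So the perturbed metric has non-negative curvature operator on $\{r\leq3\}$ for large $p$. On $\{r\geq3\}$ this follows from $f''\leq0$ and $\Rm(e^{2w_p}\bar g)\geq(1-C/p)I>f'(3)^2I$.

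It remains to remove the branch point at the origin. Fix $p$ and replace the holomorphic curve by $\frac1{\sqrt2}(\zeta^p,\zeta^{p+1},\eta\zeta)$. This curve is invariant under conjugation and the circle action with weights $(p,p+1,1)$. For small $\eta$, the corresponding system of ordinary differential equations continues it as a minimal surface up to $r=2$. As $\eta\to0$, it converges smoothly on $\{1\leq r\leq2\}$ to the previous surface, which is embedded there. Interpolate between the two on $\{\frac43\leq r\leq\frac53\}$. The resulting mean curvature $\vec H$ tends to zero smoothly. It is removed by a conformal factor $e^{2\phi}$, where $\phi$ vanishes on the surface, has normal gradient $\vec H/2$, and is supported in a fixed compact subset of $\{1<r<2\}$. We can take $\phi\to0$ smoothly, so the curvature remains positive there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
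Apply Theorems \ref{curv} and \ref{geod} to the family of Lemma \ref{family}, with $p_1$ large and a small constant speed. We obtain an embedded minimal annulus in a shell with positive curvature operator. Near both boundary spheres, the metric is a warped product over $e^{2w}\bar g$ and the annulus is a cone over a geodesic. The warping function $re^{-\kappa}$ is concave there, and its slope $e^{-\kappa}(1+\sigma\kappa')$ lies in $(e^{-3\eps},e^{-\eps})$.

At the outer end, extend the warping function to a concave function which is eventually linear with slope at least $e^{-3\eps}$. At the inner end, insert a small rescaled copy of the ball in Lemma \ref{cap} with $p=p_1$. Since $f'(4)>e^{-\eps}$, the two warping functions can be joined by a smooth concave function after a translation of $r$. The curvature operator is non-negative on both new regions, and the cones over the geodesics remain minimal.

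We obtain a complete metric on $\Real^6$ and a properly embedded minimal plane $\Sigma$. The asymptotic volume ratio is at least $1-C\eps$, so (2) follows from the Bishop-Gromov inequality after renaming $\eps$. Outside a compact set, the manifold is a cone uniformly bi-Lipschitz to $\Real^6$, and $\Sigma$ is the cone over $\gamma_{p_0,0}$. By (\ref{compare}), $\limsup_{T\to\infty}\Ent_T(\Sigma)\leq C(p_0)$. On the other hand, $\Sigma$ has area ratio at least $p_1$ in the central flat ball, so $\sup_T\Ent_T(\Sigma)\geq p_1/C$. Since $p_0$ depends only on $\eps$ and $p_1$ is arbitrarily large, the result follows.
\end{proof}

\section{On the failure of strong unique continuation}

In this section, we prove Theorem \ref{sucp}. Enlarging a metric tends to lower its eigenvalues, and we need to raise one without bound. We will lengthen only a direction in which the eigenfunction is constant. This raises the eigenvalue slightly, and we then pass to another eigenfunction which is concentrated elsewhere.

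Let $Y=S^{21}\subset\Cx^{11}$, with complex conjugation as the involution. Let $X_j$ generate the rotation of $z_j$, and let $H=\sum X_j$ be the Hopf field. For a small constant $c\geq0$ and a small torus invariant function $\phi$, define $g_{c,\phi}$ by
\[
g_{c,\phi}^{-1}=A_c+\beta\,H\otimes H,\qquad A_c=\bar g^{-1}+c\sum_{j=3}^6X_j\otimes X_j,
\]
where
\[
\beta=\frac{e^{-2\phi}(\det A_c)^{-1}-1}{A_c^{-1}(H,H)}
\]
and the determinant is taken with respect to $\bar g$. The volume form of $g_{c,\phi}$ is then $e^\phi d\vol_{\bar g}$. This metric is invariant under conjugation, it is non-decreasing in $\phi$, and $g_{0,0}=\bar g$. On functions annihilated by $H$,
\begin{equation}\label{schr}
-e^{\phi/2}\Delta_{g_{c,\phi}}e^{-\phi/2}=-\Delta_{\bar g}-c\sum_{j=3}^6X_j^2+V,
\end{equation}
where $V=\frac12\Delta_{\bar g}\phi+\frac14|\nabla\phi|^2$.

Consider the monomials
\begin{equation}\label{mono}
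P=\bar z_1^{\,k}z_2^{\nu_2}\cdots z_{11}^{\nu_{11}},\qquad\nu_2+\dots+\nu_{11}=k\geq1.
\end{equation}
They are harmonic polynomials annihilated by $H$. When $\phi=0$, the monomial $P$ is an eigenfunction of (\ref{schr}) with eigenvalue
\begin{equation}\label{value}
\Lambda_k+c(\nu_3^2+\nu_4^2+\nu_5^2+\nu_6^2),\qquad\Lambda_k=2k(2k+20).
\end{equation}

The operator (\ref{schr}) preserves the space of functions with the same torus weight $\nu=(-k,\nu_2,\dots,\nu_{11})$ as $P$. The spherical harmonics of this weight orthogonal to $P$ have degree greater than $2k$. So, for $\phi=0$, the number (\ref{value}) is the lowest eigenvalue on this space, it is simple, and the gap above it is at least $1$. For small $\|V\|_\infty$, the lowest eigenvalue $E_P$ remains simple, and it differs from (\ref{value}) by
\begin{equation}\label{pert}
\frac{\int V|P|^2}{\int|P|^2}+O(\|V\|_\infty^2).
\end{equation}
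Let $u_P$ be $e^{-\phi/2}$ times the imaginary part of the spectral projection of $P$. It is a non-zero odd eigenfunction of $g_{c,\phi}$ which depends smoothly on $c$ and $\phi$.

\begin{lem}\label{regular}
Let $u=u_P$, or let $u$ be a non-trivial linear combination of $u_P$ and $u_{\tilde P}$, where $P$ and $\tilde P$ have linearly independent weights. Then $\{du\neq0\}$ is connected and has full measure.
\end{lem}

\begin{proof}
It suffices to find a connected subset of full measure. Where all $z_j\neq0$, we use the coordinates $x_j=|z_j|^2$ on the open simplex and $\theta_j=\arg z_j$ on the torus. The ground state of weight $\nu$ is $F(x)e^{i\nu\cdot\theta}$ with $F$ real. Replacing $F$ by $|F|$ does not change the energy, so $F$ has no zeros by simplicity and the strong maximum principle. It is not constant, since it tends to zero as $x_1\to0$.

We have $u_P=F\sin(\nu\cdot\theta)$. Its differential is non-zero on $\{\cos(\nu\cdot\theta)\neq0\}$ and on every torus where $dF\neq0$. The union of these sets is connected and has full measure. If both coefficients of a combination are non-zero, then its $\theta$-derivatives all vanish only on $\{\cos(\nu\cdot\theta)=\cos(\tilde\nu\cdot\theta)=0\}$, which is a submanifold of codimension two.
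\end{proof}

The main step is the following lemma, which doubles the degree at a summable cost.

\begin{lem}\label{double}
Let $i$ be large and $K=2^i$. There is a smooth path $(\hat g_\tau,u_\tau)$ of metrics $g_{c,\phi}$ and eigenfunctions as in Lemma \ref{regular} such that
\begin{enumerate}
\item it starts at $(\bar g,\operatorname{Im}P)$ and ends at $(\bar g,\operatorname{Im}\tilde P)$, where $P$ and $\tilde P$ are monomials (\ref{mono}) with $k=K$ and $k=2K$, respectively,
\item the eigenvalue is always at least $\Lambda_K-1$,
\item $\|\hat g_\tau-\bar g\|_{C^2}\leq Ci^{-2}$,
\item $\partial_\tau\hat g_\tau\geq-2b(\tau)\hat g_\tau$, where $b\geq0$ is continuous and $\int b\,d\tau\leq Ci^{-2}$.
\end{enumerate}
Here $C$ is independent of $i$.
\end{lem}

\begin{proof}
Let $c=i^{-2}$ and $\eta=K^{-4/9}$. Consider the levels $\lambda_l=\Lambda_K+lc$ for $0\leq l\leq L$, where $L=(\Lambda_{2K}-\Lambda_K)/c\leq CK^2i^2$. Since $\eta^{-5}=K^{20/9}$, for large $i$ there are points $a_0,\dots,a_L$ in $[\frac1{40},\frac1{20}]^5$ at mutual distances at least $4\eta$.

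For each $l$, we choose a monomial $P_l$ as follows. Take $k\in[K,2K]$ with $\Lambda_k\leq\lambda_l<\Lambda_{k+1}$. By Lagrange's theorem, the integer $(\lambda_l-\Lambda_k)/c$ is a sum of four squares $\nu_3^2+\dots+\nu_6^2$, and these $\nu_j$ are at most $Ci\sqrt K$. Let $\nu_7,\dots,\nu_{11}$ be the integer parts of the coordinates of $2ka_l$. Their sum is at most $k/2$, so (\ref{mono}) determines $\nu_2\geq0$. By construction, (\ref{value}) equals $\lambda_l$. The weights of different $P_l$ are linearly independent, because $(\nu_7,\dots,\nu_{11})/2k=a_l+O(1/K)$.

Let $x=(|z_7|^2,\dots,|z_{11}|^2)$ and $S_l=\{|x-a_l|\leq\eta\}$. Under the probability measure proportional to $|P_l|^2d\vol_{\bar g}$, each $|z_j|^2$ with $j\geq2$ has a beta distribution with mean $\frac{\nu_j+1}{2k+11}$ and variance at most $1/k$. By Chebyshev's inequality, the complement of $S_l$ has probability at most
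\begin{equation}\label{conc}
C/(K\eta^2)=CK^{-1/9}.
\end{equation}

Fix a smooth function $B\geq0$, supported in the open ball of radius $2$ in $\Real^5$, with $B(\xi)=|\xi|^2$ for $|\xi|\leq1$. The functions $B_l=\eta^2B((x-a_l)/\eta)$ have disjoint supports and uniformly bounded $C^2$ norms. Since $|\nabla x_j|^2=4x_j(1-x_j)$,
\[
\Delta_{\bar g}B_l=8\sum_{j=7}^{11}x_j(1-x_j)+O(\eta)\geq\frac12\quad\text{ on }S_l.
\]
Let $\phi=c\sum_lt_lB_l$ with $0\leq t_l\leq8$. Then $\|\phi\|_{C^2}+\|V\|_\infty\leq Cc$. On $S_l$ we have $V\geq ct_l/4$, and $V=0$ if $t_l=0$. By (\ref{pert}) and (\ref{conc}), the following hold as $i\to\infty$, uniformly in $l$ and in the other parameters:
\begin{equation}\label{cross}
\begin{aligned}
E_{P_l}&=\lambda_l+o(c)&&\text{ if }t_l=0,\\
E_{P_l}&\geq\lambda_l+2c-o(c)&&\text{ if }t_l=8.
\end{aligned}
\end{equation}

We now describe the path. First move from $g_{0,0}$ to $g_{c,0}$, keeping the eigenfunction $\operatorname{Im}P_0$. Suppose that we have reached $u_{P_l}$ with $l<L$ and $t_l=t_{l+1}=\dots=t_L=0$. Increase $t_l$ and follow $u_{P_l}$. Since $\lambda_{l+1}=\lambda_l+c$, it follows from (\ref{cross}) that $E_{P_l}=E_{P_{l+1}}$ for some $t_l\in(0,8)$. Stop there, keep the metric fixed, and pass to $u_{P_{l+1}}$ through the eigenfunctions
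\[
\cos\vartheta\,u_{P_l}+\sin\vartheta\,u_{P_{l+1}},\qquad0\leq\vartheta\leq\pi/2.
\]
After reaching $u_{P_L}$, follow this eigenfunction while first $\phi$ and then $c$ are scaled to zero. Each move is parametrized so that it is constant near its ends.

Properties (1), (2) and (3) are immediate. The metric is non-decreasing except during the first move and the last two. In each of these, $c$ and $\phi$ move along a segment of size at most $Ci^{-2}$. This gives (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sucp}]
Concatenate the paths of Lemma \ref{double} for $i\geq i_0$, giving each an interval of unit length. Between consecutive paths, insert a unit interval $I_i$ on which $\hat g_\tau=\bar g$. The two monomials to be joined on $I_i$ have the same $k$. So they are equal or have independent weights, and in the second case we rotate one eigenfunction into the other. Extend the resulting family constantly to $\tau\leq0$. After multiplying by a positive smooth function of $\tau$, we may assume that $|u_\tau|\leq1$.

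We have $\hat g_\tau\to\bar g$ in $C^2$, and both $\sup_\tau\|\hat g_\tau-\bar g\|_{C^2}$ and $\int b\,d\tau$ tend to zero as $i_0\to\infty$. Let $C_1$ be a large absolute constant. For large $i_0$, there is a smooth function $\kappa:\Real\to(0,\eps/10)$ with
\[
-\kappa'>b,\qquad\kappa\geq C_1\|\hat g_\tau-\bar g\|_{C^2},\qquad\lim_{\tau\to\infty}\kappa(\tau)=0.
\]
Then $g_\tau=e^{-2\kappa}\hat g_\tau$ is admissible. The eigenvalue of $u_\tau$ is bounded for $\tau\leq0$ and tends to infinity as $\tau\to\infty$.

Apply Theorems \ref{curv} and \ref{eigen}. Take the speed so slow that $|e|\leq\kappa$ and the error added to $u_\tau$ is at most $\frac12\sup_Y|u_\tau|$. Note that $\tau\to\infty$ as $r\to0$. The metric $G$ has positive curvature operator, is $(1+\eps)$-bi-Lipschitz to the Euclidean metric, and extends continuously to the origin. The function $U$ does not vanish identically on any sphere about the origin, and
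\[
|U|\leq2\exp\left(-\int_0^{-\log r}\alpha\,ds\right).
\]
Since $\alpha$ is bounded for $r\geq1$ and tends to infinity as $r\to0$, the function $U$ has polynomial growth and vanishes to infinite order at the origin. A point is removable for bounded solutions of a uniformly elliptic equation in divergence form. So $U$ is weakly harmonic on all of $\Real^{22}$. This proves (1) and (3).

For (2), multiply $e$ by a cut off function of $\tau$ which passes from $1$ to $0$ in the interior of $I_i$. The resulting metrics are of the form (\ref{cone}), with locally bounded constants independent of $i$. So they all have positive curvature operator for one slow speed. Near the inner end of $I_i$, the metric is $dr^2+f^2\bar g$ with $f''<0$ and $\frac12<f'<1$. Continue $f$ inwards as a concave function whose slope equals $1$ near its zero. This gives a complete smooth manifold $N_i$ with non-negative curvature operator. It agrees with $(\Real^{22},G)$ outside a ball whose radius tends to zero, and (2) follows.
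\end{proof}

\begin{proof}[Proof of Corollary \ref{doubling}]
The manifolds $N_i$ above satisfy the volume bound by the Bishop-Gromov inequality, after renaming $\eps$. On the unit ball about the center of $N_i$, let $U_i$ be the harmonic function with boundary values $U$. Any limit of the $U_i$ is a bounded harmonic function on the punctured unit ball of $G$ with the same boundary values as $U$, so it equals $U$. By the maximum principle, $\sup_{B_r}|U_i|\to\sup_{B_r}|U|>0$ for each $r\leq1$. Since $U$ vanishes to infinite order, the ratios $\sup_{B_{2r}}|U|/\sup_{B_r}|U|$ are unbounded as $r\to0$. Fix $r<\frac14$ for which this ratio exceeds $K$, and take $i$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} S. Brendle, Sobolev inequalities in manifolds with nonnegative curvature, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, A. D. Aleksandrov spaces with curvatures bounded below, Russian Math. Surveys 47 (1992).

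\bibitem{CaNi} H.-D. Cao, L. Ni, Matrix Li-Yau-Hamilton estimates for the heat equation on K\"ahler manifolds, Math. Ann. 331 (2005).

\bibitem{ChCo} J. Cheeger, T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996).

\bibitem{CoNa} T. H. Colding, A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, Geom. Funct. Anal. 23 (2013).

\bibitem{DeZh} Q. Deng, X. Zhao, Failure of strong unique continuation for harmonic functions on RCD spaces, J. Reine Angew. Math. 795 (2023).

\bibitem{Ec} K. Ecker, Regularity theory for mean curvature flow, Birkh\"auser, 2004.

\bibitem{GaLi} N. Garofalo, F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, Indiana Univ. Math. J. 35 (1986).

\bibitem{GrWu} R. E. Greene, H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

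\bibitem{Ha1} R. S. Hamilton, A matrix Harnack estimate for the heat equation, Comm. Anal. Geom. 1 (1993).

\bibitem{Ha2} R. S. Hamilton, Monotonicity formulas for parabolic flows on manifolds, Comm. Anal. Geom. 1 (1993).

\bibitem{Hu} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).

\bibitem{Ka} V. Kapovitch, Regularity of limits of noncollapsing sequences of manifolds, Geom. Funct. Anal. 12 (2002).

\bibitem{Le} P. W. Y. Lee, Generalized Li-Yau estimates and Huisken's monotonicity formula, arXiv preprint, November 2012.

\bibitem{LiYa} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).

\bibitem{LiZh} X. Li, Q. S. Zhang, Matrix Li-Yau-Hamilton estimates under Ricci flow and parabolic frequency, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974).

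\bibitem{Ne} A. Nepechiy, Toward canonical convex functions in Alexandrov spaces, arXiv preprint, 2019.

\bibitem{Op} OpenAI, A counterexample to integer-degree harmonic dimension comparison, preprint, github.com/openai/math, 2026.

\bibitem{Pe1} G. Perelman, Elements of Morse theory on Aleksandrov spaces, St. Petersburg Math. J. 5 (1994).

\bibitem{Pe2} G. Perelman, A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone, in Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963).

\bibitem{Po} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996).

\end{thebibliography}

\end{document}
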